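\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide,hyperref}
\DeclareMathOperator{\osc}{osc}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Almost Everywhere Convergence of the Unwinding Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Repeated Blaschke factorization expands a holomorphic function on the unit disk into its unwinding series
$$F=c_0B_0+c_1B_0B_1+c_2B_0B_1B_2+\dots$$
Convergence in norm is known from work of Qian, Coifman--Steinerberger and Coifman--Peyri\`ere. We prove that the series converges almost everywhere on the circle for every $F\in\HH^p$, $1<p<\infty$, together with maximal and variational inequalities. The inequalities hold uniformly over all sequences of inner functions vanishing at the origin, so they contain the Carleson--Hunt theorem. In each weighted space of Coifman and Steinerberger we obtain a pointwise rate of convergence.
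\end{abstract}

\maketitle

\section{Introduction}

\subsection{The unwinding series.} A nonzero function in a Hardy space of the unit disk $\D$ factors as $F=B_0G_0$, where the Blaschke product $B_0$ carries all the zeros. Subtracting $c_0=G_0(0)$ from $G_0$ creates a zero at the origin, and possibly many others, so that we can factor again: $G_0-c_0=B_1G_1$. Continuing in this way produces the \emph{unwinding series}
$$F\sim c_0B_0+c_1B_0B_1+c_2B_0B_1B_2+\dots,$$
which goes back to Coifman and to the thesis of Nahon \cite{nahon}. Dividing out only one factor $z$ at each stage would give the Taylor series.

\subsection{The problem.} The main theorem of Coifman and Steinerberger \cite{cs} is a contraction inequality for weighted $L^2$ norms. For $F$ holomorphic near $\overline{\D}$, it shows that the remainders $G_n$ tend to zero in a norm determined by the weight. We strengthen this convergence statement in two ways: the assumption is reduced to $F\in\HH^p$ for some $p>1$, and the conclusion holds at almost every point. For Fourier series this is the theorem of Carleson \cite{carleson} and Hunt \cite{hunt}.

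\subsection{An example.} Take any Blaschke products $B_1,B_2,\dots$ vanishing at the origin, and coefficients with $|c_n|>\sum_{k>n}|c_k|$. None of the functions
$$G_n=c_n+c_{n+1}B_{n+1}+c_{n+2}B_{n+1}B_{n+2}+\dots$$
vanishes in $\D$, so the unwinding of $G_0$ reproduces the given $B_n$ (for monomials, compare \cite{csw}). The zeros created by the algorithm can therefore be placed at will. Our estimates will not depend on their location.

\subsection{Related work.} Qian \cite{qian} proved convergence in norm for $F\in\HH^2$, and Coifman and Peyri\`ere \cite{cp} extended this to $\HH^p$, $1<p<\infty$. Farnham \cite{farnham} sharpened the contraction inequality for convex and for concave weights. As for pointwise results, \cite{cs} proves uniform convergence when $F$ is holomorphic near $\overline\D$. Qian's argument, combined with the Rademacher--Menshov theorem, gives almost everywhere convergence when $\sum\log^2(n+2)|\widehat F(n)|^2<\infty$.

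The closest work is that of Mnatsakanyan \cite{mn1,mn2}. Motivated by unwinding, he proved maximal inequalities for Malmquist--Takenaka series under geometric conditions on the zeros, for instance that they stay in a compact subset of $\D$. To our knowledge, almost everywhere convergence of the unwinding series was not known even for bounded $F$.

For the trigonometric system, the variational form of the Carleson--Hunt theorem is due to Oberlin, Seeger, Tao, Thiele and Wright \cite{osttw}, and a recent preprint \cite{openai} announces almost everywhere convergence in $L\log L$. Our proof uses neither these results nor Carleson's theorem. The classical tools that it does use are credited in \S3.

\subsection{Notation and Outline.} The circle $\T$ carries normalized arc length, $\HH^p$ is the Hardy space, $P_+$ is the projection onto nonnegative frequencies and $p'=p/(p-1)$. We write $\|\cdot\|_p$ for the $L^p$ norm of a function on $\T$ or of a random variable. The $r$-variation of a sequence is
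$$\|x\|_{V^r}=\sup_{k_0<\dots<k_m}\Big(\sum_{i=1}^m|x_{k_i}-x_{k_{i-1}}|^r\Big)^{1/r}.$$
Unless another dependence is displayed, constants $C$ depend only on the exponents. The results are in \S2, the strategy and three general lemmas are in \S3, and \S4 contains the proofs.

\section{Statement of results}

\subsection{Setup.} An \emph{unwinding} of $F\in\HH^p$ consists of inner functions $B_n$ and functions $G_n\in\HH^p$ such that
$$F=B_0G_0,\qquad G_n-G_n(0)=B_{n+1}G_{n+1},\qquad B_{n+1}(0)=0\qquad(n\ge0).$$
This includes the \emph{Blaschke unwinding} of \S1.1 and the variant in \cite{cp}, which removes the entire inner factor. If some $G_n$ is constant, we continue with $B_k=z$ and $G_k=0$. We put
$$c_n=G_n(0),\qquad F_n=\sum_{k<n}c_kB_0\cdots B_k,\qquad\text{so that}\qquad F-F_n=B_0\cdots B_nG_n.$$

\subsection{Pointwise convergence.}

\begin{theorem}[Main result]\label{main}
Let $1<p<\infty$ and $r>\max(p,p')$. For every $F\in\HH^p$ and every unwinding of $F$, we have $F_n\to F$ almost everywhere on $\T$ and
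$$\Big\|\sup_n|F_n|\Big\|_p\le\Big\|\,\|(F_n)_{n\ge0}\|_{V^r}\Big\|_p\le C_{p,r}\|F\|_p.$$
\end{theorem}

\subsection{Products of inner functions.} Theorem \ref{main} follows from a linear inequality.

\begin{theorem}\label{linear}
Let $1<p<\infty$ and $r>\max(p,p')$. Let $B_1,B_2,\dots$ be inner functions vanishing at $0$, let $c_j\in\mathbb C$ be arbitrary, and set
$$\Theta_0=1,\qquad\Theta_j=B_1\cdots B_j,\qquad S_k=\sum_{j<k}c_j\Theta_j.$$
Then, for every $N$,
$$\Big\|\,\|(S_k)_{0\le k\le N}\|_{V^r}\Big\|_p\le C_{p,r}\|S_N\|_p.$$
\end{theorem}

The $\Theta_j$ are orthonormal. It follows that $\sum c_jB_1\cdots B_j$ converges almost everywhere whenever $\sum|c_j|^2<\infty$.

\subsection{Weighted spaces.} For $0=\gamma_0\le\gamma_1\le\dots$, the seminorms of \cite{cs} are
$$\|f\|_X^2=\sum_{n\ge0}\gamma_n|\widehat f(n)|^2,\qquad\|f\|_Y^2=\sum_{n\ge0}(\gamma_{n+1}-\gamma_n)|\widehat f(n)|^2.$$
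Suppose that $F$ is holomorphic near $\overline\D$, has the Blaschke factorization $F=BG$ and vanishes at $\alpha\in\D$. The main theorem of \cite{cs} states that
\begin{equation}\label{old}
\|G\|_X^2\le\|F\|_X^2-(1-|\alpha|^2)\Big\|\frac{G}{1-\overline\alpha z}\Big\|_Y^2,
\end{equation}
from which $\|G_n\|_Y\to0$ is deduced. In this setting we obtain the following.

\begin{theorem}\label{weighted}
Let $F\in\HH^2$ with $\|F\|_X<\infty$.
\begin{enumerate}
\item If $F=BG$ with $B$ inner and $G\in\HH^2$, and $(\varphi_j)$ is an orthonormal basis of $\HH^2\ominus B\HH^2$, then
$$\|G\|_X^2=\|F\|_X^2-\sum_j\|\varphi_jG\|_Y^2.$$
\item Every unwinding of $F$ satisfies $\|G_n\|_X\to0$.
\item Every unwinding of $F$ satisfies $\sqrt{\gamma_n}\,|F-F_n|\to0$ almost everywhere, and
$$\Big\|\sup_n\sqrt{\gamma_n}\,|F-F_n|\Big\|_2\le C\|F\|_X$$
with an absolute constant $C$.
\end{enumerate}
\end{theorem}

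Keeping only $\varphi_1=\sqrt{1-|\alpha|^2}/(1-\overline\alpha z)$ in the first part gives \eqref{old}. The first two parts are elementary. For finite Blaschke products the identity is implicit in \cite{cs} and explicit in \cite{farnham}, and for $\gamma_n=n$ it is a form of Carleson's formula \cite{cdir}. The third part depends on Theorem \ref{linear}. For $F$ in the Sobolev space $H^\beta$, $\beta>0$, it gives $|F-F_n|=o(n^{-\beta})$ almost everywhere.

\subsection{Sharpness.} One might expect that removing all zeros at each step improves the partial sums. At the level of distribution functions it need not.

\begin{proposition}\label{cover}
Let $g=\sum_{k=0}^Nc_kz^k$ with all $c_k\ne0$. There is $F\in\HH^\infty$ such that the partial sums of its Blaschke unwinding have the same joint distribution on $\T$ as the Taylor partial sums of $g$.
\end{proposition}

Thus Theorem \ref{main} implies the Carleson--Hunt inequality even when it is restricted to the Blaschke unwinding. The variational inequality for Fourier series fails for $r\le\max(2,p')$ \cite[\S2]{osttw}. The range of $r$ in Theorems \ref{main} and \ref{linear} is therefore optimal for $1<p\le2$. For $p>2$ we do not decide the range $2<r\le p$, and we make no claim for $p=1$.

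\section{Strategy and tools}

\subsection{The idea.} The Rademacher--Menshov argument bounds the variation of $N$ orthogonal terms at the cost of a factor $\log N$. We replace $N$ by the complexity of the path $k\mapsto S_k$ itself.

Suppose that the $r$-variation of this path is at most $R\sigma$, and that we want to know the path up to an error $\sigma$. We run a Brownian motion from the origin to the circle and subdivide the index set whenever a block of the series becomes large at the current position. Subharmonicity shows that $R^{O(1)}$ subdivisions usually suffice. They can be placed so that the blocks are almost orthogonal for the current harmonic measure. The loss is then only $(\log R)^2$, which is small enough for the estimate to improve itself.

A logarithmic loss in the number of relevant frequencies is familiar from Bourgain's work \cite{bourgain}. The use of Brownian motion for Hardy spaces follows the tradition of \cite{bgs}. The random thinning in \S4.5 is borrowed from Pugh's skip lists \cite{pugh}.

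\subsection{Brownian motion and Riesz projections.} Let $Z_t$ be planar Brownian motion started at $0$, with filtration $\FF_t$. We freeze it at the time $\tau_\T$ when it reaches a point $\zeta\in\T$. If $\tau$ is a stopping time, then on $\{\tau<\tau_\T\}$ the law of $\zeta$ given $\FF_\tau$ is the harmonic measure $\omega_{Z_\tau}$. In particular, $\zeta$ is uniformly distributed. If $u$ is continuous on $\overline\D$ and subharmonic in $\D$, then $u(Z_t)$ is a bounded submartingale.

We write $\|\cdot\|_{\omega_z}$ for the norm of $L^2(\omega_z)$. The operator
$$Q^zh=P_+h-(P_+h)(z)$$
is the orthogonal projection of $L^2(\omega_z)$ onto $\{\phi\in\HH^2:\phi(z)=0\}$. Its kernel is the space $\overline{\HH^2}$ of complex conjugates. The next lemma is an application of the good-$\lambda$ method of Burkholder and Gundy \cite{bg}.

\begin{lemma}\label{riesz}
Let $1<q<\infty$ and let $\tau_1,\dots,\tau_m\le\tau_\T$ be stopping times. Let $h_i$ be a bounded, $\FF_{\tau_i}$-measurable random element of a finite-dimensional subspace of $C^\infty(\T)$, with $h_i=0$ when $\tau_i=\tau_\T$. Then
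$$\Big\|\max_i\big|(Q^{Z_{\tau_i}}h_i)(\zeta)\big|\Big\|_q\le C_q\log(m+1)\Big\|\max_i|h_i(\zeta)|\Big\|_q.$$
\end{lemma}

\begin{proof}
Extend $h_i$ harmonically. For $t\ge\tau_i$ put
$$U^i_t=h_i(Z_t)-h_i(Z_{\tau_i}),\qquad M^i_t=(P_+h_i)(Z_t)-(P_+h_i)(Z_{\tau_i}),$$
and let both vanish for $t<\tau_i$. These are bounded continuous martingales. Since $|\nabla P_+h_i|\le|\nabla h_i|$, the quadratic variation of $M^i$ over any time interval is at most that of $U^i$. Set
$$M^*=\max_i\sup_t|M_t^i|,\qquad H^*=\sup_t\E\big[\max_i|h_i(\zeta)|\,\big|\,\FF_t\big].$$
Then $|U_t^i|\le2H^*$.

Fix $\lambda>0$ and an integer $l\ge1$, and stop all processes when some $|U^i|$ first reaches $\lambda/(2l)$. For every stopping time $\rho$, the stopped processes satisfy
$$\E\big[|M^i_\infty-M^i_\rho|^2\,\big|\,\FF_\rho\big]\le\E\big[|U^i_\infty|^2\,\big|\,\FF_\rho\big]\le\lambda^2/(2l)^2.$$
By the maximal inequality, the conditional probability that $M^i$ moves a distance $\lambda/l$ after time $\rho$ is at most $1/4$. By continuity and iteration, the conditional probability that it moves a distance $\lambda$ is at most $4^{-l}$. Let $\rho$ be the first time at which some $|M^i|$ reaches $\lambda$. For the original processes we obtain
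$$\PP(M^*>2\lambda,\ 4lH^*<\lambda)\le m4^{-l}\,\PP(M^*\ge\lambda).$$
Choose $l\le C_q\log(m+1)$ with $m4^{-l}\le2^{-q-1}$. Integration against $\lambda^{q-1}d\lambda$ gives $\|M^*\|_q\le Cl\|H^*\|_q$, and Doob's inequality finishes the proof.
\end{proof}

\subsection{Two lemmas on sequences.} The first lemma implies the variational Rademacher--Menshov inequality (see \cite{lewko}).

\begin{lemma}\label{rm}
For $x_0,\dots,x_m\in\mathbb C$, $m\ge1$,
$$\|x\|_{V^2}^2\le4\log(m+1)\sum_{i<j}\frac{|x_j-x_i|^2}{(j-i)^2}.$$
If the $x_j$ are elements of an $L^2$ space with pairwise orthogonal increments, then the $L^2$ norm of $\|x\|_{V^2}$ is at most $2(1+\log m)$ times that of $x_m-x_0$.
\end{lemma}

\begin{proof}
The averages $\mu_j=(x_0+\dots+x_j)/(j+1)$ satisfy $\mu_j-\mu_{j-1}=\frac1{j(j+1)}\sum_{i<j}(x_j-x_i)$. By Cauchy--Schwarz,
$$|\mu_m-x_0|^2\le\Big(\sum_{j=1}^m\frac{j}{(j+1)^2}\Big)\sum_{i<j}\frac{|x_j-x_i|^2}{j^2}\le\log(m+1)\sum_{i<j}\frac{|x_j-x_i|^2}{(j-i)^2}.$$
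Reversing the order gives the same bound for $|\mu_m-x_m|^2$. Hence $|x_m-x_0|^2$ obeys the asserted bound. We apply this to each block of a partition and add, noting that no pair $i<j$ lies in two blocks. The second statement follows because $\sum_{i<l\le j}(j-i)^{-2}\le1+\log m$ for each fixed $l$.
\end{proof}

The second lemma is the usual passage from jump counts to variation, as in \cite{bourgain}.

\begin{lemma}\label{jumps}
Let $1\le s<r$, $\theta=(r-s)/(2s)$ and $\lambda>0$. Let $x$ be a finite sequence. Suppose that for every integer $j\ge0$ there is a sequence $x^j$ with
$$\max_k|x_k-x^j_k|\le3\cdot2^{-j}\lambda\qquad\text{and}\qquad\|x^j\|_{V^s}\le2^{\theta j}\lambda.$$
Then $\|x\|_{V^r}\le C_0\lambda$, where $C_0$ depends only on $r$ and $s$.
\end{lemma}

\begin{proof}
Let $\delta_i$ be the moduli of the increments of $x$ along an increasing sequence of indices. If $\delta_i>12\cdot2^{-j}\lambda$, the corresponding increment of $x^j$ has modulus at least $\delta_i/2$. The sum of $\delta_i^s$ over such $i$ is therefore at most $(2^{1+\theta j}\lambda)^s$. The case $j=0$ shows that no $\delta_i$ exceeds $12\lambda$. Sorting the $\delta_i$ dyadically, we get
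$$\sum_i\delta_i^r\le\sum_{j\ge1}(24\cdot2^{-j}\lambda)^{r-s}(2^{1+\theta j}\lambda)^s\le C\lambda^r.\qedhere$$
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{linear}: reduction to an approximation statement.}
By Carath\'eodory's theorem \cite[Chapter I]{garnett}, $B_k/z$ is a locally uniform limit of finite Blaschke products. These converge weakly in $L^2(\T)$, and hence strongly, since all norms equal $1$. A subsequence converges almost everywhere. By dominated convergence we may thus assume that $B_1,\dots,B_N$ are finite Blaschke products vanishing at $0$.

We fix a finite $r>\max(p,p')$. From now on $[a,b]$ denotes an interval of integers. For $0\le j\le k\le N$, the function
$$G_{j,k}=(S_k-S_j)/\Theta_j$$
is holomorphic near $\overline\D$ and has modulus $|S_k-S_j|$ on $\T$. We have
\begin{equation}\label{cocycle}
G_{j,l}=G_{j,k}+B_{j+1}\cdots B_k\,G_{k,l}\qquad(j\le k\le l).
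\end{equation}
For $z\in\overline\D$ define
$$v(z)=\max_{0\le k_0<\dots<k_m\le N}\Big(\sum_{i=1}^m|G_{k_{i-1},k_i}(z)|^r\Big)^{1/r},\qquad v^*=\sup_tv(Z_t).$$
The function $v$ is continuous and subharmonic, and on $\T$ it equals $\|(S_k)\|_{V^r}$. Doob's inequality gives $\|v^*\|_p\le p'\|v\|_p<\infty$. The following statement is proved in \S\S4.2--4.5.

\begin{proposition}\label{key}
For every $\sigma>0$ and $R\ge2$ there are an event $\Omega$ and random linear functionals $L_0,\dots,L_N$ on $C^\infty(\T)$ with these properties.
\begin{enumerate}
\item[(a)] $\PP(\Omega)\le\PP(v^*\ge R\sigma)+CR^{-1}\,\PP(v^*\ge\sigma)$.
\item[(b)] Outside $\Omega$, we have $|L_kS_N-S_k(\zeta)|\le3\sigma$ for all $k$.
\item[(c)] If $1<q<\infty$ and $\max(q,q')<s<\infty$, then for all $f$
$$\Big\|\,\|(L_kf)_k\|_{V^s}\Big\|_q\le C(\log R)^2\|f\|_q.$$
\end{enumerate}
Moreover, $L_0=0$.
\end{proposition}

By density, the maps $f\mapsto L_kf$ extend consistently to all $L^q(\T)$, and (c) remains valid.

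\begin{proof}[Proof of Theorem \ref{linear}]
Choose $1<p_0<p<p_1$ and $s$ with $\max(p_1,p_0')<s<r$. Let $\theta$ and $C_0$ be as in Lemma \ref{jumps}, and let $R_0\ge2$ be a constant to be fixed below. Given $\lambda>0$, apply Proposition \ref{key} for each $j\ge0$ with
$$\sigma=2^{-j}\lambda,\qquad R=R_j=2^{(p+1)j}R_0.$$
Call the resulting objects $\Omega_j$ and $L^j$. By (b) and Lemma \ref{jumps},
$$\PP(v(\zeta)>C_0\lambda)\le\sum_j\PP(\Omega_j)+\sum_j\PP\big(\|L^jS_N\|_{V^s}>2^{\theta j}\lambda\big).$$
As in Marcinkiewicz interpolation, write $S_N=f_0+f_1$ with $f_0=S_N1_{\{|S_N|>\lambda\}}$. By (a), (c) and Chebyshev's inequality,
\begin{align*}
\PP(v(\zeta)>C_0\lambda)\le{}&\sum_j\Big(\PP(v^*\ge R_j2^{-j}\lambda)+CR_j^{-1}\PP(v^*\ge2^{-j}\lambda)\Big)\\
&+C\sum_{i=0}^1\sum_j\big(2^{-\theta j}\log^2R_j\big)^{p_i}\lambda^{-p_i}\|f_i\|_{p_i}^{p_i}.
\end{align*}
We integrate against $p\lambda^{p-1}d\lambda$. The first line contributes
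$$\sum_j2^{jp}(R_j^{-p}+CR_j^{-1})\|v^*\|_p^p\le CR_0^{-1}\|v\|_p^p.$$
In the second line the sums over $j$ converge, and $\int_0^\infty\lambda^{p-1-p_i}\|f_i\|_{p_i}^{p_i}\,d\lambda=\|S_N\|_p^p/|p-p_i|$. Therefore
$$C_0^{-p}\|v\|_p^p\le CR_0^{-1}\|v\|_p^p+C(R_0)\|S_N\|_p^p.$$
Since $\|v\|_p$ is finite, the first term on the right can be absorbed once $R_0$ is large in terms of $p$ and $r$.
\end{proof}

\subsection{Two estimates at a fixed point.} Fix $z\in\D$ with $v(z)\le R\sigma$ and put
$$\varepsilon_k=1-|B_k(z)|^2.$$
We regard $\varepsilon_k$ as the length of the index $k$ when seen from $z$. The indices with a large tail have bounded total length.

\begin{lemma}\label{length}
The sum of $\varepsilon_k$ over all $k\in[1,N-1]$ with $|G_{k,N}(z)|>\sigma$ is at most $(1+2\log2R)(2R)^r$.
\end{lemma}

\begin{proof}
Call these indices large. For a large $k$, let $k^+$ be the least $l>k$ with $\varepsilon_{k+1}+\dots+\varepsilon_l\ge2\log2R$, or $N$ if there is none. Then
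$$\sum_{k\le i<k^+}\varepsilon_i\le1+2\log2R.$$
If $k^+<N$, then $|B_{k+1}\cdots B_{k^+}(z)|\le1/(2R)$. Since $|G_{k^+,N}(z)|\le R\sigma$, identity \eqref{cocycle} gives $|G_{k,k^+}(z)|\ge\sigma/2$. This also holds if $k^+=N$.

Let $k_1$ be the first large index, $k_2$ the first large index with $k_2\ge k_1^+$, and so on. The disjoint sets $[k_i,k_i^+-1]$ cover all large indices. Each contributes at least $(\sigma/2)^r$ to $v(z)^r$, so there are at most $(2R)^r$ of them.
\end{proof}

On an interval of bounded length, a few partial sums approximate all the others.

\begin{lemma}\label{net}
Suppose that $\sum_{a<k<b}\varepsilon_k\le D$. For every integer $d\ge1$ there is a nondecreasing map $\kappa:[a,b]\to[a,b]$, depending measurably on $z$ and taking at most $2^d$ values, such that
$$\Big\|\max_{k\in[a,b]}|S_k-S_{\kappa(k)}|\Big\|_{\omega_z}\le C2^{-d/r}R\sigma(1+\sqrt D).$$
\end{lemma}

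\begin{proof}
For holomorphic $\phi$ we have $\|\phi-\phi(z)\|^2_{\omega_z}=\|\phi\|^2_{\omega_z}-|\phi(z)|^2$. Applying this to $G_{j,l}-c_j=B_{j+1}G_{j+1,l}$ and iterating gives
\begin{equation}\label{variance}
\|G_{j,l}-G_{j,l}(z)\|_{\omega_z}^2=\sum_{j<i<l}\varepsilon_i|G_{i,l}(z)|^2.
\end{equation}

Let $w[j,l]$ be defined like $v(z)^r$, with all indices restricted to $[j,l]$. Then $w[j,j]=0$ and $w[j,k]+w[k,l]\le w[j,l]$. For $j<l$ we split $[j,l]$ into $[j,k]$ and $[k+1,l]$, where $k$ is the largest index below $l$ with $w[j,k]\le w[j,l]/2$. Then also $w[k+1,l]\le w[j,l]/2$, because either $k+1=l$ or $w[j,k+1]>w[j,l]/2$.

Start with $[a,b]$ and repeat this splitting, leaving singletons unchanged. After $m$ rounds we have a partition $\mathcal Q_m$ into at most $2^m$ intervals, each with $w\le2^{-m}(R\sigma)^r$. Let $\kappa_m(k)$ be the left endpoint of the interval of $\mathcal Q_m$ containing $k$. Then $\kappa_m(k)=k$ for large $m$. We take $\kappa=\kappa_d$.

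For an interval $J=[j,l]\in\mathcal Q_m$ that is not a singleton, let $j'$ be the left endpoint of its right child and put $g_J=G_{j,j'}$. For $k\in J$, the quantity $|S_{\kappa_{m+1}(k)}-S_{\kappa_m(k)}|$ equals $0$ or $|g_J|$ on $\T$. Its maximum over $k$ is thus at most
$$\max_J|g_J(z)|+\Big(\sum_J|g_J-g_J(z)|^2\Big)^{1/2}.$$
By \eqref{variance} and the disjointness of the intervals, this function has $L^2(\omega_z)$ norm at most $2^{-m/r}R\sigma(1+\sqrt D)$. Summing over $m\ge d$ proves the lemma.
\end{proof}

\subsection{The stopping time construction.} Define
$$\osc_{[a,b]}(z)=\max_{a\le j\le k\le b}|G_{j,k}(z)|.$$
By \eqref{cocycle}, $\osc_{[a,b]}\le\osc_{[a,k]}+\osc_{[k,b]}$. The function $\osc_{[a,b]}^{1/2}$ is continuous and subharmonic. Set
$$K=\lceil R^{3r}\rceil,\qquad\tau^*=\tau_\T\wedge\inf\{t:v(Z_t)\ge R\sigma\}.$$

We build a growing set of \emph{marks} in $[0,N]$. Each interval between consecutive marks is either \emph{active} or \emph{retired}. At time $\tau_0=0$ the marks are $0$ and $N$, and $[0,N]$ is active. For $\ell=1,\dots,K$ let
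$$\tau_\ell=\tau^*\wedge\inf\{t\ge\tau_{\ell-1}:\osc_I(Z_t)\ge\sigma\text{ for some active }I\}.$$
If $\tau_\ell=\tau^*$, nothing is changed. Otherwise we perform step $\ell$, as follows.

Let $z=Z_{\tau_\ell}$ and let $[a,b]$ be the leftmost active interval with $\osc_{[a,b]}(z)\ge\sigma$. An index $k\in[a,b]$ is \emph{admissible} if it is an endpoint or if
\begin{equation}\label{admissible}
|B_k(z)G_{k,N}(z)|\le\sigma\qquad\text{and}\qquad|B_k(z)\cdots B_{b-1}(z)|\le K^{-2}.
\end{equation}
Let $b'$ be the first admissible index with $\osc_{[a,b']}(z)\ge\frac12\osc_{[a,b]}(z)$, and let $a'$ be the admissible index preceding it. We make $a'$ and $b'$ marks, if they are not marks already, and retire $[a',b']$. The intervals $[a,a']$ and $[b',b]$ are active unless they are single points. Several steps may take place at the same time, and retired intervals are never divided.

Let $\nu\le K$ be the number of steps performed. Note that $\nu\ge1$ implies $v^*\ge\sigma$.

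\begin{lemma}\label{count}
We have $\PP(\nu=K)\le CR^{-1}\PP(v^*\ge\sigma)$.
\end{lemma}

\begin{proof}
For the configuration after stage $\ell$, consider the subharmonic function
$$\Phi_\ell=\sum_{I\text{ active}}\osc_I^{1/2}+2\sum_{I\text{ retired}}\osc_I^{1/2}.$$
It is $\FF_{\tau_\ell}$-measurable. Suppose that step $\ell$ is performed. Let $o,o_1,o_2,o_3$ be the oscillations at $Z_{\tau_\ell}$ of $[a,b]$, $[a,a']$, $[a',b']$, $[b',b]$. The choice of $b'$ gives $o_1<o/2\le o_1+o_2$. Since $o\le o_1+o_2+o_3$, we also have $o_2+o_3\ge o/2$. Hence
$$\sqrt{o_1}+2\sqrt{o_2}+\sqrt{o_3}\ge\sqrt{o_1+o_2}+\sqrt{o_2+o_3}\ge\sqrt{2o},$$
and so $\Phi_\ell(Z_{\tau_\ell})\ge\Phi_{\ell-1}(Z_{\tau_\ell})+(\sqrt2-1)\sqrt\sigma$.

Put $\tau_{K+1}=\tau^*$ and $A=\{\nu\ge1\}\in\FF_{\tau_1}$. For $1\le\ell\le K$, optional stopping gives
$$\E\big[1_A\Phi_\ell(Z_{\tau_{\ell+1}})\big]\ge\E\big[1_A\Phi_{\ell-1}(Z_{\tau_\ell})\big]+(\sqrt2-1)\sqrt\sigma\,\PP(\nu\ge\ell).$$
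On $A$ we have $\tau^*>0$, and hence $v(Z_{\tau^*})\le R\sigma$. There are at most $2K+1$ intervals, and $\sum_I\osc_I^r\le v^r$. Summing over $\ell$ and using H\"older's inequality, we find
$$(\sqrt2-1)\sqrt\sigma\,K\,\PP(\nu=K)\le\E\big[1_A\Phi_K(Z_{\tau^*})\big]\le2(2K+1)^{1-\frac1{2r}}\sqrt{R\sigma}\;\PP(A).$$
It remains to note that $K^{-1/(2r)}\sqrt R\le R^{-1}$.
\end{proof}

\begin{lemma}\label{retired}
Suppose that $[a',b']$ is retired at the point $z$ and that $b'-a'\ge2$. Then
$$\osc_{[a',b']}(z)\le\sigma\qquad\text{and}\qquad\sum_{a'<k<b'}(1-|B_k(z)|^2)\le CR^{r+1}.$$
\end{lemma}

\begin{proof}
At the origin every index is admissible, because $B_k(0)=0$. The interval was therefore retired at a time $t>0$. It lies in an interval that was active, with oscillation below $\sigma$, during some period $(t-\delta,t)$. The first bound follows by continuity.

Every $k$ with $a'<k<b'$ violates one of the conditions \eqref{admissible}. Lemma \ref{length} applies to those violating the first, since $v(z)<R\sigma$. If $k$ is the least index violating the second, then
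$$\varepsilon_k+\dots+\varepsilon_{b-1}\le-\log|B_k(z)\cdots B_{b-1}(z)|^2\le4\log K.$$
Adding the two contributions gives the second bound.
\end{proof}

\subsection{Proof of Proposition \ref{key}, parts (a) and (b).}

\subsubsection{The exceptional event.} Let $d$ be the least integer with $2^{2d/r}\ge KR^{r+4}$, so that $d\le C\log R$. Whenever an interval $I$ with interior points is retired at a point $z$, Lemmas \ref{net} and \ref{retired} provide a map $\kappa$ on $I$. By Chebyshev's inequality, the conditional probability at that time of the event
\begin{equation}\label{failure}
\max_{k\in I}|S_k(\zeta)-S_{\kappa(k)}(\zeta)|>\sigma
\end{equation}
is at most $C2^{-2d/r}R^{r+3}\le C/(KR)$. Summing over the $K$ steps, we see that \eqref{failure} occurs for some $I$ with probability at most $CR^{-1}\PP(\nu\ge1)$. Let $\Omega$ be the union of this event with $\{v^*\ge R\sigma\}$ and $\{\nu=K\}$. Part (a) now follows from Lemma \ref{count}.

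\subsubsection{The functionals.} Put $W_0=\{0\}$ and $W_k=\Theta_{k-1}\overline{\HH^2}$ for $k\ge1$. These spaces increase with $k$, and $S_k\in W_k$. Let $P_k^z$ be the orthogonal projection of $L^2(\omega_z)$ onto $W_k$. Thus $P_0^z=0$, and for $k\ge1$
\begin{gather}
P_k^zf=f-\Theta_{k-1}Q^z(\overline{\Theta_{k-1}}f),\label{proj1}\\
P_k^z(g+\Theta_{k-1}\phi)=g+\phi(z)\Theta_{k-1}\qquad(g\in W_k,\ \phi\in\HH^2).\label{proj2}
\end{gather}
For a mark $k$, let $z_k$ be the position of the Brownian motion when $k$ first became a mark, and put $T_k=P_k^{z_k}$. In terms of the final configuration, define
$$L_kf=\begin{cases}(T_kf)(\zeta)&\text{if $k$ is a mark},\\ (T_af)(\zeta)&\text{if $a<k<b$ and $[a,b]$ is active},\\ (P^z_{\kappa(k)}T_bf)(\zeta)&\text{if $a<k<b$ and $[a,b]$ was retired at $z$}.\end{cases}$$

\subsubsection{The approximation.} For $k\ge1$ we have $S_N=S_k+\Theta_{k-1}B_kG_{k,N}$. By \eqref{proj2} and \eqref{admissible}, every mark $k\ge1$ satisfies
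\begin{equation}\label{marks}
T_kS_N=S_k+\alpha_k\Theta_{k-1},\qquad|\alpha_k|=|B_k(z_k)G_{k,N}(z_k)|\le\sigma.
\end{equation}
Here $\alpha_N=0$. Since also $T_0S_N=S_0=0$, part (b) holds at the marks.

Outside $\Omega$ we have $\tau^*=\tau_\T$ and $\nu<K$. Every finally active interval $[a,b]$ then has oscillation below $\sigma$ during $[\tau_\nu,\tau_\T)$. Hence $|S_k(\zeta)-S_a(\zeta)|\le\sigma$ for $k\in[a,b]$, and (b) holds there too.

Finally, let $k$ be interior to an interval $[a,b]$ retired at $z$, and let $j=\kappa(k)$. If $j\ge1$, then \eqref{marks} gives
$$T_bS_N=S_j+\Theta_{j-1}\big(B_jG_{j,b}+\alpha_b\Theta_{b-1}/\Theta_{j-1}\big).$$
By \eqref{proj2} and Lemma \ref{retired}, $|P_j^zT_bS_N-S_j|\le|G_{j,b}(z)|+\sigma\le2\sigma$ on $\T$. If $j=0$, this difference vanishes. Since \eqref{failure} does not occur outside $\Omega$, part (b) follows. \qed

\subsection{Proof of Proposition \ref{key}, part (c).} The marks are determined by the given series and the Brownian path. In this section $f\in C^\infty(\T)$ is arbitrary.

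\subsubsection{A maximal estimate.} Let $T^*=|f(\zeta)|+\max_k|(T_kf)(\zeta)|$, where $k$ runs over the marks. Each step creates at most two marks. By \eqref{proj1} and Lemma \ref{riesz}, with the zero function for marks that are never created,
\begin{equation}\label{tstar}
\|T^*\|_q\le C\log R\,\|f\|_q\qquad(1<q<\infty).
\end{equation}
When $[a,b]$ is retired, the function $T_bf$ and the map $\kappa$ are already determined. We apply Lemma \ref{riesz} again, to the functions $\overline{\Theta_{j-1}}\,T_bf$ with $j\ge1$ in the range of $\kappa$. There are at most $K2^d$ of them, and each has modulus at most $T^*$ at $\zeta$. This gives
\begin{equation}\label{sup}
\Big\|\max_k|L_kf|\Big\|_q\le C(\log R)^2\|f\|_q\qquad(1<q<\infty).
\end{equation}

\subsubsection{Almost orthogonality.} At step $\ell$, give $a'$ the label $2\ell-1$ if it is a new mark, and give $b'$ the label $2\ell$ if it is a new mark. For a deterministic set $\mathcal A\subset[1,2K]$, retain $0$, $N$ and the marks with labels in $\mathcal A$. Let
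$$\Sigma(\mathcal A)=\sum|(T_bf-T_af)(\zeta)|^2,$$
where the sum is over consecutive retained marks $a<b$. We claim that
\begin{equation}\label{energy}
\E\,\Sigma(\mathcal A)\le C\|f\|_2^2\qquad\text{for every }\mathcal A.
\end{equation}

We have $\E\,\Sigma(\emptyset)=\|P_N^0f\|_2^2\le\|f\|_2^2$. Add the elements of $\mathcal A$ in increasing order. An unused label changes nothing. Suppose that the next label belongs to a mark $k$ created at step $\ell$, at the point $z$. Let $a<k<b$ be its neighbors among the marks retained so far, and put
$$g=T_kf-T_af\in W_k,\qquad h=T_bf-T_kf.$$
These functions are $\FF_{\tau_\ell}$-measurable. Given $\FF_{\tau_\ell}$, the expected change in $\Sigma$ is therefore
$$-2\operatorname{Re}\langle g,h\rangle_{\omega_z}=-2\operatorname{Re}\langle g,P_k^zh\rangle_{\omega_z}.$$
By \eqref{proj1}, $f-T_bf=\Theta_{b-1}\phi$ with $\phi\in\HH^2$ and $\phi(z_b)=0$. Since $T_k=P_k^z$, formula \eqref{proj2} yields
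$$P_k^zh=-P_k^z(f-T_bf)=-B_k(z)\cdots B_{b-1}(z)\,\phi(z)\,\Theta_{k-1}.$$
If $b$ was created in the same step as $k$, then $z_b=z$ and this vanishes. Otherwise $b$ is an older mark, so it lies at or beyond the right endpoint of the interval divided at step $\ell$. Then \eqref{admissible} gives
$$|\langle g,h\rangle_{\omega_z}|\le K^{-2}\|g\|_{\omega_z}\|f-T_bf\|_{\omega_z}\le2K^{-2}\,\E\big[(T^*)^2\,\big|\,\FF_{\tau_\ell}\big].$$
There are at most $2K$ labels, so $\E\,\Sigma(\mathcal A)\le\|f\|_2^2+8K^{-1}\|T^*\|_2^2$. Together with \eqref{tstar}, this proves \eqref{energy}.

\subsubsection{Random thinning.} Let $0=k_0<\dots<k_m=N$ be the final marks and put $x_i=(T_{k_i}f)(\zeta)$. The rank of a mark in this list depends on the future of the path, so \eqref{energy} does not apply to dyadic blocks of ranks. We use random sets of labels instead.

Put each label into $\mathcal A$ with probability $\rho$, independently of the other labels and of the Brownian motion. For a fixed path, $k_i$ and $k_j$ are consecutive retained marks with probability at least $\rho^2(1-\rho)^{j-i-1}$, where $0^0=1$. Averaging \eqref{energy} gives
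$$\E\sum_{i<j}\rho^2(1-\rho)^{j-i-1}|x_j-x_i|^2\le C\|f\|_2^2.$$
We sum this over $\rho=2^{-l}$ with $0\le l\le\lceil\log_2(2K+1)\rceil$. For each $n=j-i\le2K+1$, one of these values satisfies $1/(2n)<\rho\le1/n$, and then $\rho^2(1-\rho)^{n-1}\ge1/(4en^2)$. Hence
$$\E\sum_{i<j}\frac{|x_j-x_i|^2}{(j-i)^2}\le C\log R\,\|f\|_2^2,$$
and Lemma \ref{rm} gives
\begin{equation}\label{outer}
\E\,\|x\|_{V^2}^2\le C(\log R)^2\|f\|_2^2.
\end{equation}

\subsubsection{Inside the retired intervals.} Let $y_k=L_kf-(T_af)(\zeta)$, where $a$ is the last mark not exceeding $k$. The sequence $y$ vanishes at all marks and on all active intervals. Splitting each increment that crosses a mark, we get
$$\|(L_kf)_k\|_{V^2}\le\|x\|_{V^2}+\|y\|_{V^2},\qquad\|y\|_{V^2}^2\le2\sum_{I\text{ retired}}\|(y_k)_{k\in I}\|_{V^2}^2.$$
Suppose that $I=[a,b]$ is retired at step $\ell$, at the point $z$, and put $h=T_bf-T_af$. Since $T_af\in W_a\subset W_{\kappa(k)}$, we have $y_k=(P^z_{\kappa(k)}h)(\zeta)$ for $a<k<b$. At most $2^d$ projections occur here, and they are nested and orthogonal in $L^2(\omega_z)$. The final value $y_b=0$ at most doubles the variation. Lemma \ref{rm} therefore gives
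$$\E\big[\|(y_k)_{k\in I}\|_{V^2}^2\,\big|\,\FF_{\tau_\ell}\big]\le Cd^2\|h\|_{\omega_z}^2=Cd^2\,\E\big[|h(\zeta)|^2\,\big|\,\FF_{\tau_\ell}\big].$$
The endpoints of a retired interval remain consecutive marks. Summing over $\ell$ and using \eqref{energy} with all labels, we get $\E\|y\|_{V^2}^2\le Cd^2\|f\|_2^2$. With \eqref{outer}, this shows that
\begin{equation}\label{two}
\Big\|\,\|(L_kf)_k\|_{V^2}\Big\|_2\le C\log R\,\|f\|_2.
\end{equation}

\subsubsection{Interpolation.} Fix measurable random indices $0\le n_0\le\dots\le n_N\le N$. By \eqref{two} and \eqref{sup}, the linear map
$$f\mapsto(L_{n_i}f-L_{n_{i-1}}f)_{1\le i\le N}$$
has norm at most $C(\log R)^2$ from $L^2$ to $L^2(\ell^2)$, and from $L^u$ to $L^u(\ell^\infty)$ for each $1<u<\infty$. The Riesz--Thorin theorem for mixed norms \cite{bp} gives the same bound from $L^q$ to $L^q(\ell^s)$ when $2<s<\infty$ and
$$\frac1q=\frac1s+\Big(1-\frac2s\Big)\frac1u.$$
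A suitable $u\in(1,\infty)$ exists exactly when $s>\max(q,q')$. The bound does not depend on the indices. For a given $f$ we may thus choose them to attain the variation, and (c) follows. This completes the proof of Proposition \ref{key}, and with it that of Theorem \ref{linear}. \qed

\subsection{Proof of Theorem \ref{main}.} In the notation of Theorem \ref{linear}, $F_n=B_0S_n$ and $G_0=S_n+\Theta_{n-1}B_nG_n$ for $n\ge1$. We first recall why $F_n\to F$ in $L^p$ \cite{cp,qian}. The function $\overline{\Theta_{n-1}}S_n$ is antiholomorphic. So is $\overline{\Theta_{n-1}}g$ for every polynomial $g$ of degree less than $n$, because $z^{n-1}$ divides $\Theta_{n-1}$. Since $B_nG_n$ vanishes at $0$,
$$B_nG_n=Q^0\big(\overline{\Theta_{n-1}}(G_0-g)\big).$$
The theorem of M.~Riesz gives $\|F-F_n\|_p=\|G_n\|_p\le C\inf_{\deg g<n}\|G_0-g\|_p\to0$.

Now let $N\to\infty$ in Theorem \ref{linear}. Monotone convergence gives the variational inequality, and the maximal inequality follows because $F_0=0$. A sequence of finite $r$-variation converges. Hence $F_n$ converges almost everywhere, and its limit must be $F$. \qed

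\subsection{Proof of Theorem \ref{weighted}.} Put $t_n(f)=\sum_{k\ge n}|\widehat f(k)|^2$, so that
\begin{equation}\label{layers}
\|f\|_X^2=\sum_{n\ge0}(\gamma_{n+1}-\gamma_n)\,t_{n+1}(f).
\end{equation}
The functional $h\mapsto\widehat{hG}(n)$ on $\HH^2$ has squared norm $\sum_{k\le n}|\widehat G(k)|^2$. Computing this norm in the orthonormal basis $\{\varphi_j\}\cup\{z^lB:l\ge0\}$ gives
$$\sum_{k\le n}|\widehat G(k)|^2=\sum_j|\widehat{\varphi_jG}(n)|^2+\sum_{k\le n}|\widehat F(k)|^2.$$
Since $\|F\|_2=\|G\|_2$, this says that
\begin{equation}\label{tails}
t_{n+1}(F)=t_{n+1}(G)+\sum_j|\widehat{\varphi_jG}(n)|^2.
\end{equation}
The first part follows from \eqref{layers}.

If $B(0)=0$, we may take $\varphi_1=1$ in \eqref{tails} and obtain $t_n(G)\le t_{n+1}(F)$. Along an unwinding, this gives $t_k(G_n)\le t_{k+n}(G_0)\le t_{k+n}(F)$. The second part follows from \eqref{layers} by dominated convergence.

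For the third part, note that $\|G_k\|_2^2=|c_k|^2+\|G_{k+1}\|_2^2$. Hence $\sum_{k\ge n}|c_k|^2\le t_0(G_n)\le t_n(F)$, and so $\sum\gamma_k|c_k|^2\le\|F\|_X^2$. Apply Theorem \ref{linear} with $p=2$ and $r=3$ to
$$\widetilde S_n=\sum_{k<n}\sqrt{\gamma_k}\,c_k\Theta_k.$$
The $3$-variation of this sequence has $L^2$ norm at most $C\|F\|_X$. If $\gamma_n>0$, then Theorem \ref{main} and summation by parts give, almost everywhere,
$$|F-F_n|=\Big|\sum_{k\ge n}\gamma_k^{-1/2}(\widetilde S_{k+1}-\widetilde S_k)\Big|\le\gamma_n^{-1/2}\sup_{m\ge n}|\widetilde S_m-\widetilde S_n|.$$
The supremum is bounded by the $3$-variation and tends to $0$ wherever that is finite. \qed

\subsection{Proof of Proposition \ref{cover}.} Let $g_n=\sum_{k=n}^Nc_kz^{k-n}$, and let $E$ be the set of all zeros of $g_0,\dots,g_N$ in $\D$. This set is finite and does not contain $0$. Let $\psi:\D\to\D\setminus E$ be a universal covering map with $\psi(0)=0$.

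No radial limit of $\psi$ lies in $\D\setminus E$. Otherwise the end of that radius would stay in one sheet over an evenly covered disk, and would converge to a point of $\D$. A nonconstant bounded holomorphic function has radial limits in a finite set only on a null set, so $\psi$ is inner. A nontrivial singular factor would force a radial limit $0$ \cite[Chapter II]{garnett}. Thus $\psi$ is a Blaschke product, up to a unimodular constant that does not affect the terms of an unwinding series.

Put $F=g\circ\psi$ and $G_n=g_n\circ\psi$. The $G_n$ have no zeros, and $G_n-G_n(0)=\psi\,G_{n+1}$ for $n<N$. The Blaschke unwinding of $F$ is therefore $\sum c_k\psi^k$. Finally, $\int_\T\psi^k=0$ for all $k\ge1$, so $\psi$ preserves normalized arc length on $\T$. \qed

\begin{thebibliography}{99}

\bibitem{bp} A. Benedek and R. Panzone, The spaces $L^p$, with mixed norm, Duke Math. J. 28 (1961), 301--324.

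\bibitem{bourgain} J. Bourgain, Pointwise ergodic theorems for arithmetic sets, Publ. Math. IH\'ES 69 (1989), 5--45.

\bibitem{bg} D. Burkholder and R. Gundy, Extrapolation and interpolation of quasi-linear operators on martingales, Acta Math. 124 (1970), 249--304.

\bibitem{bgs} D. Burkholder, R. Gundy and M. Silverstein, A maximal function characterization of the class $H^p$, Trans. Amer. Math. Soc. 157 (1971), 137--153.

\bibitem{cdir} L. Carleson, A representation formula for the Dirichlet integral, Math. Z. 73 (1960), 190--196.

\bibitem{carleson} L. Carleson, On convergence and growth of partial sums of Fourier series, Acta Math. 116 (1966), 135--157.

\bibitem{cp} R. Coifman and J. Peyri\`ere, Phase unwinding, or invariant subspace decompositions of Hardy spaces, J. Fourier Anal. Appl. 25 (2019), 684--695.

\bibitem{cs} R. Coifman and S. Steinerberger, Nonlinear phase unwinding of functions, J. Fourier Anal. Appl. 23 (2017), 778--809.

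\bibitem{csw} R. Coifman, S. Steinerberger and H.-T. Wu, Carrier frequencies, holomorphy and unwinding, SIAM J. Math. Anal. 49 (2017), 4838--4864.

\bibitem{farnham} S. Farnham, Blaschke decompositions on weighted Hardy spaces, arXiv:1908.04665.

\bibitem{garnett} J. Garnett, Bounded Analytic Functions, Academic Press, 1981.

\bibitem{hunt} R. Hunt, On the convergence of Fourier series, in: Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

\bibitem{lewko} A. Lewko and M. Lewko, Estimates for the square variation of partial sums of Fourier series and their rearrangements, J. Funct. Anal. 262 (2012), 2561--2607.

\bibitem{mn1} G. Mnatsakanyan, On almost-everywhere convergence of Malmquist--Takenaka series, J. Funct. Anal. 282 (2022), arXiv:2105.09552.

\bibitem{mn2} G. Mnatsakanyan, Almost everywhere convergence of a wavelet-type Malmquist--Takenaka series, arXiv:2404.13296.

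\bibitem{nahon} M. Nahon, Phase Evaluation and Segmentation, Ph.D. thesis, Yale University, 2000.

\bibitem{osttw} R. Oberlin, A. Seeger, T. Tao, C. Thiele and J. Wright, A variation norm Carleson theorem, J. Eur. Math. Soc. 14 (2012), 421--464.

\bibitem{openai} OpenAI, Almost-everywhere Fourier convergence in $L\log L$, preprint, September 2026, github.com/openai/math.

\bibitem{pugh} W. Pugh, Skip lists: a probabilistic alternative to balanced trees, Comm. ACM 33 (1990), 668--676.

\bibitem{qian} T. Qian, Intrinsic mono-component decomposition of functions: an advance of Fourier theory, Math. Methods Appl. Sci. 33 (2010), 880--891.

\end{thebibliography}

\end{document}
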